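\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition} \newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\ff}{{\mathsf f}}
\newcommand{\jy}{\langle y \rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[]{Blow-up above the scaling regularity for energy sub-critical nonlinear wave systems on $\bR^3$}
\author{Claude}
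\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider energy sub-critical wave systems on $\bR^3$ with a non-negative potential. They are locally well-posed above the scaling regularity $s_c$, and their finite energy solutions are global. We show that solutions of regularity $s > s_c$ can nevertheless blow up in finite time. For nonlinearities of degree $3 \leq p < 5$ that obey power-type bounds on $k$ derivatives, $2 \leq k \leq p$, we determine the threshold for global well-posedness of the class: it is $s_c + \frac{1-s_c}{2k+1}$. For $p > 3$ the blow-up has probability zero under the unit-scale randomization of the data.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem for the system of wave equations
\begin{equation} \label{equ:ivp}
 \left\{ \begin{aligned}
  -\partial_t^2 u + \Delta u &= \nabla G(u), \qquad u \colon \bR \times \bR^3 \to \bR^m, \\
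  (u, \partial_t u)|_{t=0} &= (f_1, f_2) \in \cH^s := H^s_x(\bR^3) \times H^{s-1}_x(\bR^3),
 \end{aligned} \right.
\end{equation}
where $G \geq 0$ grows at most like $|u|^{p+1}$ and $3 \leq p < 5$. The model case is the defocusing power nonlinearity $\nabla G(u) = |u|^{p-1}u$. Conservation of the energy
\[
 E(u) = \int_{\bR^3} \frac12 |\partial_t u|^2 + \frac12 |\nabla u|^2 + G(u) \, dx
\]
gives global solutions for $s = 1$. Strichartz estimates give local solutions above the scaling exponent $s_c = \frac32 - \frac{2}{p-1}$, see \cite{LS}. Our main result is that these local solutions need not be global. We also locate the regularity at which global well-posedness is lost, and it lies strictly between $s_c$ and $1$.

\medskip

Much work has gone into closing the gap between the local and the global theory. For the power nonlinearity, Kenig, Ponce and Vega \cite{KPV} obtained global solutions for $s$ close to $1$ by Bourgain's high-low method \cite{B98}. Roy \cite{Roy} reached $s > \frac{13}{18}$ for $p = 3$ using the almost conservation laws of \cite{CKSTT}. Dodson \cite{D1, D2} reached $s = s_c$ for radial data. Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} removed the symmetry for $3 < p < 5$, assuming an a priori bound on the critical norm. For the cubic Schr\"odinger equation on $\bR^3$, Su and Zhao \cite{SZ} recently covered all sub-critical regularities. Such results suggest that, given a positive sub-critical energy, any remaining gap is a defect of the method.

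\medskip

A second line of work, going back to Burq and Tzvetkov \cite{BT} for wave equations, discards a null set of data. L\"uhrmann and Mendelson \cite{LM1, LM2} proved almost sure global well-posedness on $\bR^3$ for the power nonlinearity with $3 < p < 5$ and $s > \frac{p-1}{p+1}$. Sun and Xia \cite{SX} obtained $s > \frac{p-3}{p-1}$ on the torus, and Oh and Pocovnicu \cite{OP} treated $p = 5$. These results leave open whether the discarded data can actually blow up. Blow-up with a positive potential was found by Tao \cite{Tao}, but for energy super-critical systems.

\subsection{Admissible potentials}

We retain two features of the power nonlinearity, namely the sign of the potential and the size of its derivatives.

\begin{definition}
Let $3 \leq p < 5$ and let $k \geq 2$ be an integer. The class $\cG(p,k)$ consists of all $G \in C^{k+1}(\bR^m)$, $m \geq 1$, such that
\begin{equation} \label{equ:class}
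 G \geq 0 \quad \text{and} \quad |D^j G(u)| \lesssim |u|^{p+1-j} \quad \text{for } u \neq 0, \ 0 \leq j \leq k+1.
\end{equation}
\end{definition}

A \emph{strong solution} of \eqref{equ:ivp} is a distributional solution with $(u, \partial_t u) \in C_t \cH^s$ and $u \in L^{2(p-1)}_{t,loc} L^{2(p-1)}_x$. For $s_c < s < 1$ there is a unique strong solution on a time interval that depends only on the $\cH^s$ norm of the data, see Lemma~\ref{lem:lwp}.

\subsection{Statement of the main results}

Set
\[
 s_* = s_c + \frac{1 - s_c}{2k+1}.
\]

\begin{theorem} \label{thm:blowup}
Let $3 \leq p < 5$, $k \geq 2$ and $s_c < s < s_*$. Then there exist a $C^\infty$ potential $G \in \cG(p,k)$ and radial, compactly supported data in $\cH^s$ such that the strong solution of \eqref{equ:ivp} blows up in finite time.
\end{theorem}

For $k \leq p$ the exponent $s_*$ cannot be increased.

\begin{theorem} \label{thm:gwp}
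Let $3 \leq p < 5$, $2 \leq k \leq p$ and $s_* < s < 1$. Then for every $G \in \cG(p,k)$ and all data in $\cH^s$, the strong solution of \eqref{equ:ivp} is global.
\end{theorem}

Random data do not see this threshold. Let $f^\omega$ be the unit-scale randomization of $f = (f_1, f_2)$ from \cite{LM2}, recalled in Section~\ref{sec:prob}, and let $u_f^\omega$ be its free evolution.

\begin{theorem} \label{thm:as}
Let $3 < p < 5$, $G \in \cG(p,2)$ and $\max \bigl\{ \frac{p-2}{p-1}, \frac{2(p-3)}{p-1} \bigr\} < s < 1$. Let $f \in \cH^s$. Then for almost every $\omega$, the problem \eqref{equ:ivp} with data $f^\omega$ has a unique global strong solution, and
\[
 (u, \partial_t u) \in (u_f^\omega, \partial_t u_f^\omega) + C(\bR; \cH^1).
\]
\end{theorem}

\begin{remark}
The lower bound in Theorem~\ref{thm:as} is smaller than $s_c$. If the data of Theorem~\ref{thm:blowup} are randomized with signs $\pm 1$, then almost every choice of signs gives a global solution, while the constant choice $+1$ gives blow-up. Thus the exceptional set can be non-empty even at sub-critical regularity.
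\end{remark}

The solution in Theorem~\ref{thm:blowup} is a shrinking bubble that is fed by radiation of much higher frequency. A bubble of size $K^{-1}$ has energy $K^{2(1-s_c)}$. The bounds \eqref{equ:class} allow it to couple with strength $n^{-k}$ to waves of frequency $nK$, and then it can double its energy in time $n^{2k}/K$. These times are summable over dyadic $K$ if $n$ is slightly less than $K^{1/(2k)}$. The waves that must be supplied have $\cH^s$ norm $K^{1-s_c} (nK)^{s-1}$, which is summable for $s < s_*$.

There is an obstruction to this picture. The bubble is held up by internal oscillations, which carry a charge. Energy and charge can only be absorbed together, yet for $p > 3$ scaling requires the energy to grow and the charge to decay. We therefore run the bubble in a cycle, like a heat engine. It absorbs charge when its frequency is high and emits charge when its frequency is low.

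\begin{remark}
From Tao \cite{Tao} we take the strategy of choosing the stress-energy tensor first, realizing it by Nash's embedding theorem, and defining $G$ last. His solution is discretely self-similar with smooth data, which energy conservation rules out here. The new elements are the slowly modulated bubble, its coupling to high frequency waves, and the cycle. The bubble is modeled on Coleman's $Q$-balls \cite{Col}. The absorption is a time-reversed form of radiation damping, see \cite{SW}.
\end{remark}

\begin{remark}
The proof of Theorem~\ref{thm:gwp} uses an almost conservation law as in \cite{CKSTT}, and frequency-dependent time intervals as in \cite{Roy} and \cite{D3}. Besides the energy, we control its flux through null planes. The flux enters through a plane wave decomposition, an idea of Tataru \cite{Tat} and of Klainerman and Rodnianski \cite{KR}. The power nonlinearity lies in $\cG(p,3)$, so it is globally well-posed for $s > s_c + \frac17(1-s_c)$ without symmetry.
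\end{remark}

\begin{remark}
The potential in Theorem~\ref{thm:blowup} is specially constructed. It depends on $s$, the number $m$ of components is a large absolute constant, and $G$ is not bounded below by $c|u|^{p+1}$. We do not decide whether the scalar power nonlinearity is globally well-posed for all $s > s_c$. Theorem~\ref{thm:blowup} shows that a proof would have to use more than \eqref{equ:class} for any fixed $k$. The endpoint $s = s_*$ and the optimality of $s_*$ for $k > p$ also remain open.
\end{remark}

\subsection{Notation}

We write $\Box = \partial_t^2 - \Delta$, $F = \nabla G$ and $u[t] = (u(t), \partial_t u(t))$. A dot denotes the real inner product, also on $\bC^n = \bR^{2n}$. The notation $X \lesssim Y$ means $X \leq CY$ with $C$ depending on fixed parameters. Fix a radial $\varphi \in C_c^\infty(\bR^3)$ equal to $1$ for $|\xi| \leq 1$ and to $0$ for $|\xi| \geq 2$. For dyadic $N \geq 1$, the projection $P_{\leq N}$ has symbol $\varphi(\xi/N)$. We put $P_1 = P_{\leq 1}$, $P_N = P_{\leq N} - P_{\leq N/2}$ and $u_N = P_N u$. All other notation is local to the section in which it appears.

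\medskip

\noindent {\it Organization of the paper:} Section~\ref{sec:prelim} contains the local theory and the results that we quote. Theorems~\ref{thm:blowup}, \ref{thm:gwp} and \ref{thm:as} are proved in Sections~\ref{sec:blowup}, \ref{sec:gwp} and \ref{sec:as}, which can be read independently.

\section{Preliminaries} \label{sec:prelim}

\subsection{Deterministic preliminaries}

Call $(q,r)$ admissible if $2 < q \leq \infty$, $2 \leq r < \infty$ and $\frac1q + \frac1r \leq \frac12$, and put $\gamma(q,r) = \frac32 - \frac1q - \frac3r$. We use the Strichartz estimates in the following form, in which the low frequencies are covered by Bernstein's inequality.

\begin{proposition}[\cite{GV, KT}] \label{prop:strichartz}
Let $0 < s < 1$, $|J| \leq 1$ and $t_0 \in J$. If $(q,r)$ and $(\tilde q, \tilde r)$ are admissible with $\gamma(q,r) \leq s$ and $\gamma(\tilde q, \tilde r) \leq 1-s$, then
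\[
 \|u[\cdot]\|_{L^\infty_J \cH^s} + \|u\|_{L^q_J L^r_x} \lesssim \|u[t_0]\|_{\cH^s} + \|\Box u\|_{L^{\tilde q'}_J L^{\tilde r'}_x}.
\]
Moreover, $\|e^{\pm it|\nabla|} P_{\leq M} g\|_{L^q_t L^\infty_x} \lesssim M^{\frac32 - \frac1q} \|g\|_{L^2}$ for $q > 2$.
\end{proposition}

\begin{lemma} \label{lem:lwp}
Let $G \in \cG(p,2)$ and $s_c < s < 1$.
\begin{enumerate}
\item Two solutions that are locally in $L^{2(p-1)}_{t,x}$ on a backward light cone, and have the same data on its base, agree on the cone.
\item Data in $\cH^s$ have a unique strong solution, on a time interval depending only on their norm.
\item If $f_n \to f$ in $\cH^s$, and the solutions with data $f_n$ exist on $[0,1]$ and are bounded in $L^{2(p-1)}_{t,x}$ there, then the solution with data $f$ exists on $[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X = L^{2/s}_t L^{2/(1-s)}_x$ and $Y = L^{2/(1+s)}_t L^{2/(2-s)}_x$. Proposition~\ref{prop:strichartz} applies to these spaces, and H\"older's inequality gives
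\begin{equation} \label{equ:difference}
 \|F(u) - F(v)\|_Y \lesssim \bigl( \|u\|_{L^{2(p-1)}_{t,x}} + \|v\|_{L^{2(p-1)}_{t,x}} \bigr)^{p-1} \|u - v\|_X.
\end{equation}
Since $s > s_c$, Proposition~\ref{prop:strichartz} also controls $L^q_t L^{2(p-1)}_x$ for some $q > 2(p-1)$. This gains a power of $|J|$, and a contraction in $X \cap L^{2(p-1)}_{t,x}$ gives the existence in (2). For (3), apply \eqref{equ:difference} on a bounded number of intervals on which the first factor is small. The solutions then form a Cauchy sequence in all of these norms. For (1), argue in the same way with $s$ replaced by $\frac12$ and with norms restricted to a compact subcone. The restriction is allowed by finite speed of propagation, and the $L^4_{t,x}$ norms are finite because $2(p-1) \geq 4$.
\end{proof}

We also use the classical fact that data in $\cH^2$ have global solutions in $C_t \cH^2$. It follows from the sub-critical local theory in $\cH^1$, conservation of energy and persistence of regularity. The next result is the embedding $V^2 \subset U^q$.

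\begin{proposition}[{\cite[Section 2]{HHK}}] \label{prop:variation}
Let $q > 2$. Suppose that $\Psi \colon [t_0, t_1] \to L^2$ is continuous, that $\Psi(t_0) = 0$, and that $\sum_i \|\Psi(s_{i+1}) - \Psi(s_i)\|_{L^2}^2 \leq 1$ for every partition $(s_i)$. Then $\Psi = \sum_n c_n a_n$ on $[t_0, t_1)$, where $\sum_n |c_n| \lesssim_q 1$ and each $a_n$ is a step function $\sum_i 1_{J_i} g_i$ with disjoint intervals $J_i$ and $\sum_i \|g_i\|_{L^2}^q \leq 1$.
\end{proposition}

\subsection{Geometric preliminaries}

A map is \emph{free} if its first and second partial derivatives are linearly independent at each point. An example on $S^2$ is $x \mapsto (x_i, x_i x_j)_{i \leq j}$.

\begin{theorem}[Nash \cite{Nash}, G\"unther \cite{Gun}] \label{thm:nash}
There is an integer $d \geq 9$ with the following properties. Every smooth metric on $S^2$ equals $d\iota \cdot d\iota$ for a smooth $\iota \colon S^2 \to \bR^d$. Moreover, let $\iota_0 \colon S^2 \to \bR^d$ be smooth and free, and let $n \geq 2$. Then for every smooth symmetric $2$-tensor $h$ that is small enough in $C^{n,1/2}$, there is a smooth $\iota$ with $d\iota \cdot d\iota = d\iota_0 \cdot d\iota_0 + h$ and $\|\iota\|_{C^n} \leq C(\iota_0, n)$.
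\end{theorem}

We need a non-compact version with bounds. The localization below is also due to Nash.

\begin{lemma} \label{lem:nash}
Let $\cW \subset \bR^2$ be a closed convex polygonal region, possibly unbounded, and let $w$ be the exponential of a linear function. Let $h$ be a smooth metric on $\cW$ such that $w^{-1} h$ is uniformly positive definite and has bounded derivatives of every order $\geq 0$. Then for each $n \geq 2$ there is a smooth $\xi \colon \bR^2 \to \bR^{50d}$ with $d\xi \cdot d\xi = h$ on $\cW$ and $|\partial^\gamma \xi| \lesssim w^{1/2}$ for $|\gamma| \leq n$.
\end{lemma}

\begin{proof}
Consider first a family of smooth metrics on $S^2$ that is uniformly positive and bounded in $C^{n+1}$. Choose a free map $\iota_0$ so small that $g_0 = d\iota_0 \cdot d\iota_0$ is less than all of them. The family is precompact in $C^{n,1/2}$, so each member $g$ is close to one of finitely many members $g_i$. Write $g = (g_i - g_0) + (g_0 + g - g_i)$ and apply the two parts of Theorem~\ref{thm:nash} to the two summands. This realizes the family by maps into $\bR^{2d}$ that are bounded in $C^n$.

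By Stein's extension theorem \cite[Chapter VI]{Stein} and a cutoff, we may assume that $\cW = \bR^2$. Choose a smooth $\pi \colon \bR^2 \to S^2$ that equals the north pole outside $B(0,2)$, maps $B(0,\frac32)$ diffeomorphically onto a cap, and maps no other point into that cap. For $z \in \bZ^2$ let $\pi_z = \pi(\cdot - z)$, and let $\eta_z$ be a translation invariant partition of unity with $\eta_z$ supported in $B(z,1)$. For small $c > 0$ the tensor $h' = h - c \sum_z w(z) \pi_z^* g_{S^2}$ is positive. Hence
\[
 h = \sum_z w(z) \pi_z^* g_z, \qquad g_z = c\, g_{S^2} + w(z)^{-1} (\pi_z)_* (\eta_z h').
\]
The metrics $g_z$ form a family as above. Realize them by maps $\iota_z$ that vanish at the north pole. Then $w(z)^{1/2} \iota_z \circ \pi_z$ is supported in the closure of $B(z,2)$. Summing these maps separately over each of the $25$ classes of $z$ modulo $5$ gives the components of $\xi$.
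\end{proof}

\subsection{Probabilistic preliminaries} \label{sec:prob}

Let $(\Pi_n)_{n \in \bZ^3}$ be the Fourier multipliers given by the integer translates of an even bump function that form a partition of unity. The randomization of \cite{LM2} is
\[
 f^\omega = \Bigl( \sum_n h_n(\omega) \Pi_n f_1, \sum_n l_n(\omega) \Pi_n f_2 \Bigr).
\]
Here $h_{-n} = \overline{h_n}$ and $l_{-n} = \overline{l_n}$. Apart from this symmetry, the real and imaginary parts are independent, centered and uniformly sub-Gaussian. For $3 < p < 5$ put $q(p) = \frac{2p}{p-3}$.

\begin{lemma}[{\cite[Section 2.2]{LM2}}] \label{lem:random}
Let $0 < s' < s$ and $f \in \cH^s$. Almost surely $f^\omega \in \cH^s$, $f_1^\omega \in L^{p+1}_x$, $\langle \nabla \rangle^{s'} u_f^\omega \in L^2_{t,loc} L^\infty_x$, and $u_f^\omega \in L^q_{t,loc} L^r_x$ for all $2 \leq q, r < \infty$.
\end{lemma}

\section{Proof of Theorem~\ref{thm:blowup}} \label{sec:blowup}

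We first construct a profile that obeys the local conservation laws of energy, momentum and charge. We then find a potential for which it is a solution near the bubble. Finally we continue that solution to a backward light cone.

The blow-up time will be $t = 0$. Since $s < s_*$ and $1 - s_c = \frac{2}{p-1} - \frac12$, we can fix $a$ with
\begin{equation} \label{equ:a}
 \frac{2}{p-1} < a < \frac65, \qquad a - \frac12 < (1-s) \Bigl( 1 + \frac{1}{2k} \Bigr).
\end{equation}
Let $\delta > 0$ be small depending on $a$, $p$ and $k$, and let $b = 100/\delta$. In exponents of the form $C\delta$, the constant $C$ depends only on $k$. For $t < 0$ and $r = |x|$ put
\begin{gather*}
 K = K(t) = |t|^{-1/\delta}, \qquad \sigma = \log K, \qquad \nu = \dot\sigma / K = \delta^{-1} K^{\delta - 1}, \\
 y = Kr, \qquad \ell = \log \jy, \qquad w = K^{2a} \jy^{-2b}.
\end{gather*}
We use $(\sigma, \ell)$ as coordinates. Smooth functions of $(\sigma, \ell)$ are smooth across the axis $r = 0$. We have
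\[
 \partial_t = K \nu Z, \quad Z = \partial_\sigma + (1 - e^{-2\ell}) \partial_\ell, \qquad \partial_r = \ell_r \partial_\ell, \quad \ell_r = K y \jy^{-2}.
\]
We work in $\sigma \geq \sigma_0$ and increase $\sigma_0$ whenever convenient. The bubble will occupy the region
\[
 \cW = \{ \sigma \geq \sigma_0, \ 0 \leq \ell \leq \delta \sigma + 1 \},
\]
on which $\jy \lesssim K^\delta$ and $\nu \jy^2$ is small. We write $H = \cO(w')$ if $H$ and each of its derivatives in $(\sigma, \ell)$ are $O(w')$. We write $H \approx w'$ if in addition $H \gtrsim w'$.

\medskip

\noindent {\bf The cycle.} Let $c_0 > 0$ be a small constant. Define
\[
 \beta = \frac{18 + \cos \sigma}{20}, \qquad Q_0 = c_0 K^{2a-2} e^{L \sin \sigma}, \qquad \log E_0 = \int_0^\sigma \beta \, \partial_\sigma \log Q_0 \, d\sigma.
\]
The last integrand is periodic with mean $\frac{9}{10}(2a-2) + \frac{L}{40}$, and we choose $L$ so that this mean is $2a - 1$. With $\omega = \beta E_0 / Q_0$ we then have
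\begin{equation} \label{equ:cycle}
 E_0 \approx K^{2a-1}, \qquad \omega \approx c_0^{-1} K, \qquad \dot E_0 = \omega \dot Q_0,
\end{equation}
with constants independent of $c_0$. These are the intended energy, frequency and charge of the bubble. Let $\theta(t)$ be a primitive of $\omega$.

\medskip

\noindent {\bf The radiation.} Since $\dot E_0 = \cO(\nu K^{2a})$, we can write $\dot E_0 = P^+ - P^-$ with $P^\pm \approx \nu K^{2a}$. Choose $\eta \in C_c^\infty(-1,1)$ with $\sum_j \eta(\sigma - j)^2 = 1$. Choose a smooth $\zeta(y)$ equal to $0$ for $y \leq 1$ and to $1$ for $y \geq 2$. For $j \geq 0$ and a phase $\vartheta \in \bR / 2\pi\bZ$ set $n_j = \lceil e^{j/(2k)} \rceil$ and
\[
 g_j^\pm(t) = \eta(\sigma - j) \frac{\sqrt{P^\pm}}{n_j \omega} e^{i n_j (\theta + \vartheta)}, \qquad \psi_j^\pm = \frac{\zeta(y)}{r} g_j^\pm(t \pm r).
\]
Let $\psi \in \bC^4$ consist of the sums of the $\psi_j^+$ and of the $\psi_j^-$, each taken separately over even and over odd $j$. The terms in each sum have disjoint supports.

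\medskip

\noindent {\bf The coordinate field.} Let $\Upsilon \geq \frac12$ be a smooth function of $y^2$ with positive derivative, equal to $y$ for $y \geq 2$. Define
\[
 \chi = \varrho^{-1} K(\tau)^{a - 1 - \delta} e^{i\tau} \in \bC, \qquad \varrho = \Upsilon / K(t), \quad \tau = t - \varrho.
\]
Then $\chi = \cO(K^{a - \delta} \jy^{-1})$ on $\cW$. The purpose of $\chi$ is that its value determines $(t,r)$.

\medskip

Both $\chi$ and $\psi$ are free waves for $y \geq 2$. Hence the quantities
\[
 \cD_\bullet = \Box \chi \cdot \partial_\bullet \chi + \Box \psi \cdot \partial_\bullet \psi, \qquad \bullet \in \{t, r, \vartheta\},
\]
are supported in $y \leq 2$. To compute them, note that
\begin{equation} \label{equ:boxpsi}
 r \Box \psi_j^\pm = 2 (\zeta_t \mp \zeta_r) \dot g_j^\pm (t \pm r) + (\zeta_{tt} - \zeta_{rr}) g_j^\pm(t \pm r).
\end{equation}
The oscillating factors cancel in all inner products, and
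\begin{gather*}
 \sum_j |\dot g_j^\pm|^2 = P^\pm (1 + \cO(\nu^2)), \qquad \sum_j \dot g_j^\pm \cdot i n_j g_j^\pm = P^\pm / \omega, \\
 \sum_j |g_j^\pm|^2 = \cO(K^{-2} P^\pm), \qquad \sum_j g_j^\pm \cdot \dot g_j^\pm = \cO(\nu K^{-1} P^\pm).
\end{gather*}
For $1 \leq y \leq 2$, replacing the argument $t \pm r$ by $t$ causes a relative error $\cO(\nu)$. By \eqref{equ:cycle} we obtain
\begin{equation} \label{equ:defects}
\begin{aligned}
 \cD_t &= - r^{-2} (\zeta^2)_r \dot E_0 + \cO(\nu K^{2a + 3 - 2\delta}), \\
 \cD_\vartheta &= - r^{-2} (\zeta^2)_r \dot Q_0 + \cO(\nu^2 K^{2a+2}), \qquad \cD_r = \ell_r \, \cO(K^{2a + 2 - 2\delta}).
\end{aligned}
\end{equation}
These functions do not depend on $\vartheta$. We now add the fields that form the bubble.

\begin{proposition} \label{prop:profile}
If $c_0$ is small and $\sigma_0$ is large, there are smooth functions $\rho_\pm$, $V$ and $\xi \in \bR^{50d}$ on $\cW$ with the following properties. Put
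\[
 \phi = \bigl( \rho_+ e^{i(\theta + \vartheta + \ell)}, \rho_- e^{i(\theta + \vartheta - \ell)} \bigr), \qquad \bar u = (\chi, \phi, \xi, \psi), \qquad \ff = -\Box \bar u.
\]
Then, in the three variables $(\sigma, \ell, \vartheta)$,
\begin{equation} \label{equ:closed}
 dV = \ff \cdot d\bar u.
\end{equation}
Moreover, $\rho_\pm \approx \jy^{-1} w^{1/2}$, $|\partial^\gamma \xi| \lesssim w^{1/2}$ for $|\gamma| \leq k+3$, and $V \approx K^2 \jy^{-2} w$. For $y \geq 2$,
\begin{equation} \label{equ:AW}
 A := \ff_\phi \cdot \phi \approx K^2 \jy^{-2} w, \qquad W := V - \tfrac12 A \approx K^2 \jy^{-2} w.
\end{equation}
\end{proposition}

\begin{proof}
Let $T_{tt}$, $T_{tr}$, $T_{rr}$ denote the inner products of the $t$ and $r$ derivatives of $(\phi, \xi)$. Put
\[
 q = \phi_t \cdot i\phi, \qquad \jmath = \phi_r \cdot i\phi, \qquad e = V + \tfrac12 (T_{tt} + T_{rr}).
\]
The $\vartheta$, $t$ and $r$ components of \eqref{equ:closed} read
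\begin{align}
 \partial_t q - r^{-2} \partial_r (r^2 \jmath) + \cD_\vartheta &= 0, \label{equ:charge} \\
 \partial_t e - r^{-2} \partial_r (r^2 T_{tr}) + \cD_t &= 0, \label{equ:energy} \\
 \partial_t T_{tr} + \partial_r (e - T_{tt} - T_{rr}) - \tfrac2r T_{rr} + \cD_r &= 0. \label{equ:momentum}
\end{align}
We solve these linear equations for all $r \geq 0$, and then find $\phi$ and $\xi$ on $\cW$.

\medskip

\noindent {\bf Step 1:} \emph{The conservation laws.} By \eqref{equ:defects} and $dt = d\sigma / (K\nu)$, there are functions
\[
 Q = Q_0 + \cO(\nu K^{2a-2}), \qquad E = E_0 + \cO(K^{2a-1-2\delta})
\]
with $\dot Q = -\int_0^\infty \cD_\vartheta \, r^2 dr$ and $\dot E = -\int_0^\infty \cD_t \, r^2 dr$. The first error is obtained by integrating from $\sigma = \infty$, and the second by integrating from a finite time.

Let $\varpi$ be the multiple of $K^3 \jy^{-2b-2}$ with $\int_0^\infty \varpi \, r^2 dr = 1$, so that $E_0 \varpi \approx K^2 \jy^{-2} w$. Let $\Lambda$ be a large constant, and take $\sigma_0$ so large that $\Lambda \nu \leq 1$. Define
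\begin{gather*}
 q = Q \varpi, \qquad T_{rr} = -\mu \, r \varpi_r = 2(b+1) \mu \, y^2 \jy^{-2} \varpi, \\
 e = (\omega Q - 2\mu) \varpi + T_{rr} + \int_r^\infty \cD_r \, dr + \Lambda K^2 \nu^2 w,
\end{gather*}
where $\mu(t)$ is determined by $\int_0^\infty e \, r^2 dr = E$. Since $\int_0^\infty T_{rr} \, r^2 dr = 3\mu$, this gives
\[
 \mu = (1 - \beta) E_0 + \cO(K^{2a-1-2\delta}).
\]
Next set
\begin{gather*}
 \jmath = \frac{1}{r^2} \int_0^r (\partial_t q + \cD_\vartheta) \, r^2 dr, \qquad T_{tr} = \frac{1}{r^2} \int_0^r (\partial_t e + \cD_t) \, r^2 dr, \\
 T_{tt} = \omega q + \Lambda K^2 \nu^2 w - \int_r^\infty \partial_t T_{tr} \, dr, \qquad V = e - \tfrac12 (T_{tt} + T_{rr}).
\end{gather*}
Equations \eqref{equ:charge} and \eqref{equ:energy} hold by definition. Equation \eqref{equ:momentum} holds because
\[
 e - T_{tt} - T_{rr} = -2\mu \varpi + \int_r^\infty (\cD_r + \partial_t T_{tr}) \, dr.
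\]

By the choice of $Q$ and $E$, the integrals defining $\jmath$ and $T_{tr}$ vanish at $r = \infty$. We estimate them from $0$ when $y \leq 1$ and from $\infty$ when $y \geq 1$. With $\tilde w = (1 + \nu \jy^2) w$ we have $e = \cO(K^2 \jy^{-2} \tilde w)$, and hence
\begin{equation} \label{equ:fluxes}
 \jmath = \ell_r \, \cO(\nu w), \quad T_{tr} = \ell_r \, \cO(K \nu \tilde w), \quad \int_r^\infty \partial_t T_{tr} \, dr = \cO(K^2 \nu^2 \tilde w).
\end{equation}
The constants do not depend on $\Lambda$. On $\cW$ we have $\tilde w \approx w$, so as $\sigma \to \infty$,
\begin{equation} \label{equ:V}
 V = \bigl( \tfrac12 \beta - 2(1 - \beta) + o(1) \bigr) E_0 \varpi + \tfrac12 T_{rr}.
\end{equation}
Since $\frac{17}{20} \leq \beta \leq \frac{19}{20}$, this proves $V \approx K^2 \jy^{-2} w$.

\medskip

\noindent {\bf Step 2:} \emph{The field $\phi$.} The identities $q = \phi_t \cdot i\phi$ and $\jmath = \phi_r \cdot i\phi$ hold if
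\[
 \rho_+^2 - \rho_-^2 = \jmath / \ell_r, \qquad \omega (\rho_+^2 + \rho_-^2) + \ell_t (\rho_+^2 - \rho_-^2) = q.
\]
By \eqref{equ:fluxes}, the solution is $\rho_\pm^2 = \frac{q}{2\omega} (1 + \cO(\nu \jy^2))$, which is positive on $\cW$. Since $\ell_t = \cO(K\nu)$, we find
\begin{equation} \label{equ:phi}
 |\phi_t|^2 = \omega q + \cO(K^2 \nu^2 w), \qquad \phi_t \cdot \phi_r = \ell_r \, \cO(K \nu w),
\end{equation}
again with constants independent of $\Lambda$. By \eqref{equ:cycle} we also have $K^2 q / \omega \lesssim c_0^2 E_0 \varpi$. Hence, for large $\sigma_0$,
\begin{equation} \label{equ:phismall}
 K^2 |\partial_\ell \phi|^2 + \bigl| \Box |\phi|^2 \bigr| \leq C_b \, c_0^2 E_0 \varpi,
\end{equation}
with $C_b$ independent of $c_0$. It follows that
\[
 A = |\phi_t|^2 - |\phi_r|^2 - \tfrac12 \Box |\phi|^2 = \bigl( \beta + O(c_0^2) + o(1) \bigr) E_0 \varpi.
\]
Together with \eqref{equ:V} this gives
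\[
 W = \bigl[ (1 - \beta) \bigl( (b+1) y^2 \jy^{-2} - 2 \bigr) + O(c_0^2) + o(1) \bigr] E_0 \varpi,
\]
and \eqref{equ:AW} follows for small $c_0$.

\medskip

\noindent {\bf Step 3:} \emph{The field $\xi$.} It remains to solve $d\xi \cdot d\xi = h$, where $h = T - d\phi \cdot d\phi$ at fixed $\vartheta$. By \eqref{equ:fluxes}, \eqref{equ:phi} and \eqref{equ:phismall}, for small $c_0$ we have
\begin{gather*}
 h(\partial_\ell, \partial_\ell) = 2(b+1) \mu K^{-2} \jy^2 \varpi - |\partial_\ell \phi|^2 \approx w, \\
 h(Z, \partial_\ell) = \cO(w), \qquad h(Z,Z) = \Lambda w + \cO(w).
\end{gather*}
The constants are independent of $\Lambda$. So for large $\Lambda$, the tensor $w^{-1} h$ is uniformly positive definite on $\cW$. Lemma~\ref{lem:nash} with $n = k+3$ provides $\xi$.
\end{proof}

We turn to the potential. From now on the components of $\bar u$ carry bars, and $u = (z, \phi, \xi, \psi)$ denotes a point of $\bR^m = \bC \times \bC^2 \times \bR^{50d} \times \bC^4$. On the sector $-1 < \arg z < 0$ define
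\[
 \hat\sigma(z) = \log K(\arg z), \quad \hat\ell(z) = (a - \delta) \hat\sigma(z) - \log |z|, \quad D(z) = e^{\hat\ell(z)} - e^{\delta \hat\sigma(z)}.
\]
On $\cW$ we have
\[
 (\hat\sigma, \hat\ell)(\bar\chi) = (\sigma, \log \Upsilon) + \cO(\nu \jy), \qquad \partial_\ell \log \Upsilon \approx 1.
\]
Since $\cW$ is convex, $\bar\chi$ is a diffeomorphism from $\cW$ onto its image. The image is closed, because $|\bar\chi| \gtrsim K^{a - 2\delta}$. We may therefore regard $\sigma$, $\ell$ and $K$ as functions of $z$. As $|\arg z| \sim K^{-\delta}$,
\begin{equation} \label{equ:zderiv}
 |D_z^j (\sigma, \ell)| \lesssim K^{-j(a - 3\delta)} \quad \text{for } j \geq 1.
\end{equation}

\begin{proposition} \label{prop:potential}
Let $0 < \eps_0 < 1$ and let $\sigma_0$ be large. There is a smooth $G \in \cG(p,k)$ with the following properties.
\begin{enumerate}
\item $\nabla G(\bar u) = \ff$ on the part of $\cW$ where $\sigma \geq \sigma_0 + 2$ and $D(\bar\chi) \leq \eps_0$.
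\item $G$ and $\nabla G$ vanish where $D(z) \geq 2\eps_0$.
\item Suppose that $|D(z)| \leq 4$, $|\phi| + |\xi| \leq K^{-40}$ and $|\psi| \leq K^a$. Then
\[
 |\nabla G(u)| \lesssim K^2 (|\phi| + |\xi|) + K^{-90}, \qquad |D^2 G(u)| \leq C_1 K^2,
\]
where $C_1$ does not depend on $\eps_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We extend the profile to $\ell \geq -c$, for a small $c > 0$, keeping all upper and lower bounds. We construct non-negative functions $G_{\rm in}$ for $y \leq 4$ and $G_{\rm out}$ for $y \geq 3$, each with value $V$ and gradient $\ff$ along $\bar u$ for $\ell \geq 0$. Let $\Xi \colon \bR \to [0,1]$ be smooth, equal to $1$ on $(-\infty, 1]$ and to $0$ on $[2, \infty)$.

\medskip

\noindent {\bf Case 1:} $y \leq 4$. The pair $(z, \arg \phi_+)$ determines $(\sigma, \ell, \vartheta)$. We use it to regard $\bar u$, $\ff$ and $V$ as functions of $u$. Write $U = (\phi, \xi)$ and set
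\[
 G_{\rm in} = \Xi \Bigl( \frac{|U - \bar U|^2}{K^{2a - 2\delta}} \Bigr) \Bigl[ V + \ff_U \cdot (U - \bar U) + \Xi \Bigl( \frac{|\psi|^2}{K^{2a - 1/k}} \Bigr) \ff_\psi \cdot (\psi - \bar\psi) \Bigr].
\]
On the support we have $|\phi_+| \sim K^a$, so $G_{\rm in}$ is smooth. By Proposition~\ref{prop:profile} and \eqref{equ:boxpsi},
\[
 V \sim K^{2a+2}, \quad |\ff_U| \lesssim K^{a+2}, \quad |\ff_\psi| \lesssim \nu^{\frac12} K^{a+2}, \quad |\bar\psi| \lesssim \nu^{\frac12} K^{a - \frac{1}{2k}}.
\]
Thus $V$ dominates the bracket, and $G_{\rm in} \geq 0$. Near the image of $\bar u$ we have $G_{\rm in} = V + \ff \cdot (u - \bar u)$. On the image, \eqref{equ:closed} therefore gives $dG_{\rm in} = dV + \ff \cdot du - \ff \cdot d\bar u = \ff \cdot du$.

We now count derivatives. Since $\theta(t) + \vartheta = \arg \phi_+ - \ell$, the bound \eqref{equ:zderiv} shows that each derivative in $u$ costs at most $K^{-a + C\delta}$, except in the last term. The phases in that term are
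\[
 n_j \bigl( \arg \phi_+ - \ell + \theta(t \pm r) - \theta(t) \bigr), \qquad \theta(t \pm r) - \theta(t) = \cO(1),
\]
so there each derivative costs $K^{\frac{1}{2k} - a + C\delta}$. That term has size $\nu^{1/2} K^{2a + 2 - \frac{1}{2k}}$, and $\nu^{1/2} \lesssim K^{-\frac12 + \delta}$. Its smallness pays for exactly $k+1$ factors of $K^{\frac{1}{2k}}$. Hence
\begin{equation} \label{equ:Gbound}
 |D^j G_{\rm in}| \lesssim K^{2 + (2-j)a + C\delta} \quad \text{for } 0 \leq j \leq k+1.
\end{equation}

\medskip

\noindent {\bf Case 2:} $y \geq 3$. Here $\ff_\chi = 0$ and $\ff_\psi = 0$, so the $\vartheta$ component of \eqref{equ:closed} gives $\ff_\phi \cdot i\bar\phi = 0$. The Hermitian product $\langle \ff_\phi, \bar\phi \rangle$ is therefore real and equal to $A$. Set
\[
 G_{\rm out} = \frac{\bigl( 2W + \ff_\xi \cdot (\xi - \bar\xi) \bigr)^2}{4W} + \frac{|\langle \ff_\phi, \phi \rangle|^2}{2A}.
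\]
The common phase of $\ff_\phi$ drops out, so the coefficients depend only on $z$. At $\bar u$ the value is $W + \frac12 A = V$, and the derivatives in $\phi$, $\xi$ and $\psi$ agree with $\ff$. Differentiating $G_{\rm out}(\bar u) = V$ and using \eqref{equ:closed} gives $(\nabla G_{\rm out} - \ff) \cdot d\bar u = 0$. Since $d\bar\chi$ has rank two, the derivatives in $z$ agree with $\ff$ as well.

We have $|\ff_\phi| + |\ff_\xi| \lesssim K^2 \jy^{-1} w^{1/2}$ and $|\ff_\xi \cdot \bar\xi| \lesssim W$. By \eqref{equ:AW}, $G_{\rm out}$ is a polynomial in $(\phi, \xi)$ whose coefficients of degree $0$, $1$ and $2$ are
\begin{equation} \label{equ:coefficients}
 O(K^2 w), \qquad O(K^2 w^{1/2}), \qquad O(K^2).
\end{equation}
The same bounds hold for their first $k+1$ derivatives in $(\sigma, \ell)$. In particular $G_{\rm out}$ obeys \eqref{equ:Gbound} for $|u| \lesssim K^{a + \delta}$.

\medskip

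Glue $G_{\rm in}$ and $G_{\rm out}$ by a partition of unity in $\ell$. This preserves the value and the gradient along $\bar u$. Multiply the result by
\[
 \Xi \bigl( D(z)/\eps_0 \bigr) \, \Xi(-3\ell / c) \, \Xi(\sigma_0 + 3 - \sigma) \, \Xi \bigl( |u|^2 K^{-2a - 2\delta} \bigr)
\]
and extend by zero. This defines a smooth $G \geq 0$ that satisfies (1), (2) and \eqref{equ:Gbound}. On its support, $K^{a - 2\delta} \lesssim |u| \lesssim K^{a + \delta}$. Since $a(p-1) > 2$ and $\delta$ is small, \eqref{equ:Gbound} implies \eqref{equ:class}.

In the situation of (3) we have $\jy \sim K^\delta$, and so $w^{1/2} \sim K^{a - 100}$. The claim follows from \eqref{equ:coefficients}. The constant $\eps_0$ enters only through derivatives in $z$. Every term of $D^2 G$ with such a derivative has a factor $w^{1/2}$ or $|\phi| + |\xi|$, and is therefore $o(1)$.
\end{proof}

The cutoff in $D$ creates a small error. We remove it by solving the radial equation outward in $r$, across a thin shell. No stability of the bubble in time is needed.

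\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Take $\vartheta = 0$ and choose $t_1 < 0$ with $\sigma(2t_1) \geq \sigma_0 + 3$. Let $\tau_\pm = t \pm r$ and $K_- = K(\tau_-)$. On the region $2t_1 \leq \tau_- \leq \tau_+ < 0$ define
\[
 \tilde u = \bigl( \bar\chi, \ \Xi(D(\bar\chi)/\eps_0) \, (\bar\phi, \bar\xi), \ \bar\psi \bigr).
\]
For $y \geq 2$ we have $D := D(\bar\chi) = K_- r - K_-^\delta$. By Proposition~\ref{prop:potential}, the error $\Box \tilde u + \nabla G(\tilde u)$ is supported in $\eps_0 \leq D \leq 2\eps_0$ and is $O(K_-^{-90})$.

Let $\cS = \{ 0 \leq D \leq 3\eps_0 \}$. We seek $u = \tilde u + v/r$ with $v = 0$ for $D \leq 0$. The equation for $v$ is
\[
 4 \partial_{\tau_+} \partial_{\tau_-} v = \mathcal N(v) := -r \bigl( \Box \tilde u + \nabla G(\tilde u + v/r) \bigr).
\]
Consider the integral equation
\begin{equation} \label{equ:sideways}
 v(\tau_-, \tau_+) = -\frac14 \iint_{\cS \cap \{ \tau_-' \geq \tau_-, \ \tau_+' \leq \tau_+ \}} \mathcal N(v) \, d\tau_-' \, d\tau_+'.
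\end{equation}
The two boundary curves of $\cS$ are graphs over $\tau_-$ with slope $1 + o(1)$. So for a point of $\cS$, the domain of integration has diameter $O(\eps_0 / K_-)$. By Proposition~\ref{prop:potential}(3), $\mathcal N$ has Lipschitz constant $O(K_-^2)$ on $|v| \leq K_-^{-50}$, uniformly in $\eps_0$. For small $\eps_0$, the right side of \eqref{equ:sideways} is therefore a contraction on the continuous functions on $\cS$ with $\sup K_-^{50} |v| \leq 1$.

Extend the fixed point to $D \geq 3\eps_0$ by \eqref{equ:sideways}. Since $|\mathcal N(v)| \lesssim K_-^{-48}$ on $\cS$, we have $|v| + |\partial v| \lesssim K_-^{-48}$ everywhere. The $z$ component of $u$ is then $\bar\chi (1 + O(K_-^{-47}))$. Hence $e^{\hat\ell}$ and $e^{\delta \hat\sigma}$ change by factors $1 + O(K_-^{-46})$, and $D(z) > 2\eps_0$ wherever $D \geq \frac52 \eps_0$. There $\nabla G(u) = 0$ and $\Box \tilde u = 0$, so $\mathcal N(v)$ vanishes. Thus $u$ is a $C^1$ solution of \eqref{equ:ivp} in the cone $\{ t_1 \leq t < 0, \ r < |t| \}$.

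\medskip

We next examine the data on the ball $r < |t_1|$. Apart from the waves $\psi_j^+$ with $j$ large, $u(t_1)$ is Lipschitz and $\partial_t u(t_1)$ is bounded. That part extends to radial, compactly supported data in $\cH^1$. For large $j$, the data of $\psi_j^+$ are $r^{-1} (g_j^+, \dot g_j^+)(t_1 + r)$, and they are supported in $|t_1|/2 \leq r < |t_1|$. The function $g_j^+$ is supported in an interval of length $O(e^{-\delta j})$, on which $K \sim e^j$. Therefore
\[
 \|\dot g_j^+\|_{L^2} + n_j e^j \|g_j^+\|_{L^2} \lesssim e^{j(a - \frac12)},
\]
and interpolation gives
\[
 \|\psi_j^+[t_1]\|_{\cH^s} \lesssim \|g_j^+\|_{H^s(\bR)} \lesssim e^{j(a - \frac12)} \, e^{-j(1-s)(1 + \frac{1}{2k})}.
\]
By \eqref{equ:a} this is summable. So $u[t_1]$ is the restriction to the ball of radial, compactly supported data in $\cH^s$.

By Lemma~\ref{lem:lwp}(1), the strong solution with these data agrees with $u$ in the cone for as long as it exists. But $|u| \gtrsim K^a$ for $y \leq 1$, and $a(p-1) > 2$, so
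\[
 \int_{t_1}^0 \int_{|x| \leq 1/K} |u|^{2(p-1)} \, dx \, dt \gtrsim \int_{t_1}^0 K \, dt = \infty.
\]
The strong solution therefore does not extend to $t = 0$. A translation in time completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:gwp}} \label{sec:gwp}

We first prove a bilinear estimate and then use it in a bootstrap argument. All time intervals lie in $[0,1]$, and $H, K, L, M, N$ are dyadic. For $e \in S^2$ put
\[
 \|w\|_{e,J} = \sup_{c \in \bR} \|w\|_{L^2(\{ t \in J, \ x \cdot e = t + c \})}, \quad \|w\|_{\cF(J)} = \|w\|_{L^\infty_J H^1_x} + \sup_{e} \|e \times \nabla w\|_{e,J}.
\]
These norms are invariant under spatial translations, so convolution with an $L^1_x$ kernel is bounded on them. Let $A_M = \{ M/4 \leq |\xi| \leq 4M \}$.

\begin{proposition} \label{prop:bilinear}
Let $\phi = e^{\pm it|\nabla|} g$ with $\hat g$ supported in $A_M$. For every $\eps > 0$,
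\[
 \|w \phi\|_{L^2_J L^2_x} \lesssim_\eps M^\eps \|w\|_{\cF(J)} \|g\|_{L^2}.
\]
\end{proposition}

\begin{proof}
Proposition~\ref{prop:strichartz} gives $\|\phi\|_{L^2_J L^\infty_x} \lesssim M^{1+\eps} \|g\|_{L^2}$. This handles bounded $M$, and also the part $(1 - P_{\leq M/128}) w$. So we may assume that $\hat w$ is supported in $|\xi| \leq M/64$.

For dyadic $1 \leq \lambda \leq M$, choose nested partitions $\mathcal C_\lambda$ of $S^2$ into sets of diameter at most $\lambda / M$, such that each cap of that radius meets $O(1)$ sets. For $\Gamma \in \mathcal C_\lambda$, pick $e_\Gamma \in \Gamma$ and let $\Gamma' \in \mathcal C_{2\lambda}$ be its parent. Let $\phi_\Gamma$ and $g_\Gamma$ be the parts of $\phi$ and $g$ with $\xi / |\xi| \in \Gamma$. Let $w_\Gamma$ be obtained from $w$ by the multiplier $\varphi(e_\Gamma \times \xi / \lambda)$. Since $w_\Gamma = w$ for $\lambda = M$,
\[
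 w \phi = \sum_{\Gamma \in \mathcal C_1} w_\Gamma \phi_\Gamma + \sum_{\lambda < M} \sum_{\Gamma \in \mathcal C_\lambda} (w_{\Gamma'} - w_\Gamma) \phi_\Gamma.
\]
Each product has spatial Fourier support in $\{ \xi \cdot e_\Gamma \geq M/8, \ |e_\Gamma \times \xi| \lesssim \lambda \}$. For fixed $\lambda$ these sets have bounded overlap. There are $O(\log M)$ values of $\lambda$, so it suffices to bound each product by $\|w\|_{\cF(J)} \|g_\Gamma\|_{L^2}$.

For $\Gamma \in \mathcal C_1$, the function $\widehat{w_\Gamma}$ is supported in a tube of radius $2$, on which $\langle \xi \rangle^{-2}$ is integrable. Hence $\|w_\Gamma\|_{L^\infty_x} \lesssim \|w\|_{H^1_x}$, which handles the first sum.

For the second sum let $e \in \Gamma$. Where the symbol of $w \mapsto w_{\Gamma'} - w_\Gamma$ is non-zero and $|\xi| \leq M/32$, we have $\lambda/2 \leq |e \times \xi| \leq 6\lambda$. Multiplying this symbol by $\varphi(64\xi/M) (e \times \xi) / |e \times \xi|^2$ gives a bump function of height $\lambda^{-1}$, adapted to an $M \times \lambda \times \lambda$ box along $e$. Thus $w_{\Gamma'} - w_\Gamma$ is the convolution of $e \times \nabla w$ with a kernel of mass $O(\lambda^{-1})$, and
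\[
 \|w_{\Gamma'} - w_\Gamma\|_{\mp e, J} \lesssim \lambda^{-1} \|w\|_{\cF(J)}.
\]
In polar coordinates, $\phi_\Gamma = \int_\Gamma \phi^e(x \cdot e \pm t) \, de$. By Cauchy--Schwarz and Plancherel,
\[
 \int_\Gamma \|\phi^e\|_{L^2(\bR)} \, de \lesssim |\Gamma|^{1/2} M \|g_\Gamma\|_{L^2} \lesssim \lambda \|g_\Gamma\|_{L^2}.
\]
Minkowski's inequality and the last two estimates give the claim.
\end{proof}

Fix a small $\eps > 0$ and define
\begin{align*}
 \|\phi\|_{S_M(J)} &= \|\phi\|_{L^\infty_J L^2_x} + M^{-1-\eps} \|\phi\|_{L^2_J L^\infty_x} + M^{-\eps} \sup_{\|w\|_{\cF(J)} \leq 1} \|w \phi\|_{L^2_J L^2_x}, \\
 \|h\|_{Y_M(J)} &= \sup \Bigl\{ \Bigl| \int_J \int h \cdot \phi \, dx \, dt \Bigr| : \operatorname{supp} \hat\phi(t) \subset A_M, \ \|\phi\|_{S_M(J)} \leq 1 \Bigr\}.
\end{align*}

\begin{lemma} \label{lem:linear}
If $M \geq 2$ and $J = [t_0, t_1]$, then
\[
 M \|u_M\|_{S_M(J)} + \|\partial_t u_M\|_{S_M(J)} \lesssim \|u_M[t_0]\|_{\cH^1} + \|\Box u\|_{Y_M(J)}.
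\]
\end{lemma}

\begin{proof}
Interpolate Proposition~\ref{prop:bilinear} with the bound $\|w\phi\|_{L^\infty_J L^2_x} \lesssim M^{3/2} \|w\|_{\cF(J)} \|g\|_{L^2}$. Together with Proposition~\ref{prop:strichartz}, this shows that free waves with frequencies in $A_M$ are bounded in $S_M$, even with $L^2_J$ replaced by $L^q_J$ for some $q > 2$. Now let $\Psi_\pm(t) = \int_{t_0}^t e^{\mp it'|\nabla|} P_M \Box u \, dt'$. Testing against $\sum_i 1_{J_i} e^{\pm it|\nabla|} P_M g_i$ with $\sum_i \|g_i\|_{L^2}^2 \leq 1$ bounds the quadratic variation of $\Psi_\pm$ by $C \|\Box u\|_{Y_M(J)}^2$. Apply Proposition~\ref{prop:variation}, and use the $L^q_J$ bounds on each step function.
\end{proof}

By Lemma~\ref{lem:lwp}(3), time reversal and iteration, Theorem~\ref{thm:gwp} is a consequence of the following a priori bound.

\begin{proposition}
Assume the hypotheses of Theorem~\ref{thm:gwp}. If $u[0] \in \cH^2$ and $\|u[0]\|_{\cH^s} \leq R$, then $\|u\|_{L^{2(p-1)}_{t,x}([0,1] \times \bR^3)} \leq C(R)$.
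\end{proposition}

\begin{proof}
Fix $1 - s < \alpha < 1 - s_*$, and let $N$ be large depending on $R$. Choose a dyadic $K_0 \sim N^{2k/(2k+1)}$, and put
\[
 \bar M = \max(M, N), \qquad \Lambda_M = \bar M^\alpha, \qquad \Lambda = N^\alpha, \qquad \tau_M = (M / \bar M)^{2k}.
\]
Then $\tau_{K_0} \sim K_0^{-1}$. Since $\alpha < \frac{2k}{2k+1} (1 - s_c)$, there is $0 < \delta < 1$ such that
\begin{equation} \label{equ:mu}
 \mu_H := \Lambda_H^{p-1} H^{\frac{p-5}{2}} = \bigl( \Lambda_H H^{s_c - 1} \bigr)^{p-1} \lesssim \bar H^{-\delta} \quad \text{for all } H \geq K_0.
\end{equation}
We take $\eps$ much smaller than $\delta$. Let $v = P_{\leq N} u$, and assume that on $[0,T]$,
\begin{gather}
 \|v\|_{\cF} + \|v_t\|_{L^\infty_t L^2_x} + N^{-1} \|v_t\|_{\cF} \leq \Lambda, \label{equ:B1} \\
 M \|u_M\|_{S_M(J)} + \|\partial_t u_M\|_{S_M(J)} \leq \Lambda_M \quad \text{for } M > K_0, \ |J| \leq \tau_M. \label{equ:B2}
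\end{gather}
These bounds hold with room to spare for small $T$. The best constants in them are continuous in $T$, because $u[\cdot] \in C_t \cH^2$ and only finitely many $M$ matter. It suffices to improve both by a factor $\frac12$.

\medskip

\noindent {\bf Step 1:} \emph{Product estimates.} Let $U_L = \sum_{K \leq L} |u_K|$ for $L \leq \infty$. The estimates of this step remain valid if each factor is translated in $x$. By \eqref{equ:B1}, \eqref{equ:B2} and Bernstein's inequality,
\begin{equation} \label{equ:basic}
 \|u_K\|_{L^\infty_t L^2_x} \lesssim \Lambda_K / K, \qquad \|U_K\|_{L^\infty_{t,x}} \lesssim K^{1/2} \Lambda_K.
\end{equation}
We claim that
\begin{equation} \label{equ:a-est}
 \|U_\infty \phi\|_{L^2_J L^2_x} \lesssim \bar M^{C\eps} \Lambda_M \|\phi\|_{S_M(J)}.
\end{equation}
For $K < N$ use $\|u_K\|_{\cF} \lesssim \Lambda$. For $N \leq K \leq M$ put $u_K$ in $L^2_t L^\infty_x$. For the remaining $K$ put $u_K$ in $L^\infty_t L^2_x$ and $\phi$ in $L^2_t L^\infty_x$. Summing over $K$ gives \eqref{equ:a-est}.

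Next we claim that if $\max(K, K_0) \leq L$ and $|J| \leq \tau_L$, then
\begin{equation} \label{equ:b-est}
 \|U_L^{p-2} u_K\|_{L^2_J L^2_x} \lesssim (L/K)^k \bar L^{-\delta + C\eps}.
\end{equation}
Let $K' = \max(K, K_0)$. Write $U_L = \sum_{K' \leq H \leq L} w_H$, with $w_{K'} = U_{K'}$ and $w_H = |u_H|$ for $H > K'$. On an interval $I$ with $|I| \leq \tau_H$,
\[
 \|w_H u_K\|_{L^2_I L^2_x} \lesssim \bar H^{C\eps} \Lambda_H^2 / K.
\]
For $H > K'$ this is the $L^2_t L^\infty_x$ bound in \eqref{equ:B2}. For $H = K > K_0$ it is \eqref{equ:a-est} and \eqref{equ:B2}. For $H = K_0$ it is \eqref{equ:basic} and $\tau_{K_0} \sim K_0^{-1}$. We bound the other $p-3$ powers of $w_H$ by \eqref{equ:basic}, and split $J$ into $O(\tau_L / \tau_H)$ such intervals. This yields
\[
 \|w_H^{p-2} u_K\|_{L^2_J L^2_x} \lesssim \Bigl( \frac LH \Bigr)^k \Bigl( \frac{\bar H}{\bar L} \Bigr)^k \frac HK \, \bar H^{C\eps} \mu_H.
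\]
There are $O(\log L)$ values of $H$, so \eqref{equ:mu} gives \eqref{equ:b-est}.

\medskip

\noindent {\bf Step 2:} \emph{The nonlinearity.} Let $K_0 \leq L \leq M$ and $|J| \leq \tau_L$. We claim that
\begin{equation} \label{equ:F-low}
 \|F(P_{\leq L} u)\|_{Y_M(J)} \lesssim \bar M^{C\eps} \Lambda_M (L/M)^k \bar L^{-\delta}.
\end{equation}
A test function for $Y_M$ is a sum of terms $M^{-k} \partial^\gamma \phi$ with $|\gamma| = k$ and $\|\phi\|_{S_M(J)} \lesssim 1$. Integrate by parts and apply the chain rule. Since $k \leq p$, the resulting terms are bounded by
\[
 M^{-k} \iint U_L^{p-n} \, |\nabla^{j_1} u_{K_1}| \cdots |\nabla^{j_n} u_{K_n}| \, |\phi|, \qquad 1 \leq n \leq k, \quad \sum_i j_i = k, \quad K_i \leq L.
\]
Each $\nabla^j u_K$ is the convolution of $u_K$ with a kernel of mass $O(K^j)$. Let $K = \max_i K_i$, and bound all factors but one of frequency $K$ by translates of $U_L$. Up to translations, the term is then at most
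\[
 C (K/M)^k \|U_L \phi\|_{L^2_J L^2_x} \|U_L^{p-2} u_K\|_{L^2_J L^2_x}.
\]
So \eqref{equ:F-low} follows from \eqref{equ:a-est} and \eqref{equ:b-est}. Moreover, $|F(u) - F(P_{\leq M} u)| \lesssim \sum_{L > M} U_L^{p-1} |u_L|$. Using \eqref{equ:a-est} and \eqref{equ:b-est} with $K = L$, we conclude that
\begin{equation} \label{equ:F-full}
 \|F(u)\|_{Y_M(J)} \lesssim \bar M^{-\delta + C\eps} \Lambda_M \quad \text{for } M \geq K_0, \ |J| \leq \tau_M.
\end{equation}
Let $h = u - v$. In the same way, \eqref{equ:b-est} gives
\begin{equation} \label{equ:high}
 \|U_\infty^{p-2} h\|_{L^2_{t,x}} \leq \|U_\infty^{p-1} - U_N^{p-1}\|_{L^2_{t,x}} \lesssim \sum_{L > N} \|U_L^{p-2} u_L\|_{L^2_{t,x}} \lesssim N^{-\delta + C\eps}.
\end{equation}

\medskip

\noindent {\bf Step 3:} \emph{Energy and flux.} We have $\Box v + F(v) = \mathcal R_1 - \mathcal R_2 - \mathcal R_3$, where
\[
 \mathcal R_1 = (1 - P_{\leq N}) F(u), \qquad \mathcal R_2 = DF(v) h, \qquad \mathcal R_3 = F(u) - F(v) - DF(v) h.
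\]
Let $\eta$ increase from $0$ to $1$, where $\eta'$ is a Schwartz function that is positive on $[-1,1]$ and has Fourier support in $[-\frac18, \frac18]$. Put $\Theta = \eta(N(x \cdot e - t - c))$, and let $\mathfrak e$ be the energy density of $v$. Then
\begin{equation} \label{equ:flux}
 \frac{d}{dt} \int \Theta \, \mathfrak e + \int N \eta' \Bigl( \frac12 |v_t + e \cdot \nabla v|^2 + \frac12 |e \times \nabla v|^2 + G(v) \Bigr) = \int \Theta v_t \cdot (\mathcal R_1 - \mathcal R_2 - \mathcal R_3).
\end{equation}
We also allow $\Theta = 1$, with $\eta' = 0$. We show that the integral of the right side over any $[0,t] \subset [0,T]$ is $O(\Lambda^2 N^{-\delta + C\eps})$.

The spatial frequencies of $\Theta$ are at most $N/8$. Hence
\[
 (1 - P_{\leq N}) (\Theta v_t) = (1 - P_{\leq N}) \bigl( \Theta \, \partial_t (u_{N/2} + u_N) \bigr).
\]
This function has frequencies in $A_N$, and its $S_N$ norm is $O(\Lambda)$ by \eqref{equ:B2}. So \eqref{equ:F-full} handles $\mathcal R_1$.

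Since $DF$ is symmetric, $v_t \cdot \mathcal R_2 = \partial_t F(v) \cdot h$, and we integrate by parts in time. The boundary terms are bounded by
\[
 \|v\|_{L^6_x}^3 \|v\|_{L^\infty_x}^{p-3} \|h\|_{L^2_x} \lesssim \Lambda^2 \mu_N.
\]
For $M > N$, the function $\partial_t (\Theta u_M)$ has frequencies in $A_M$ and $S_M$ norm $O(\Lambda_M)$. By \eqref{equ:F-low} with $L = N$, the remaining integral is bounded by
\[
 \sum_{M > N} M^{C\eps} \Lambda_M^2 (N/M)^k N^{-\delta} \lesssim \Lambda^2 N^{-\delta + C\eps}.
\]

Finally, $|\mathcal R_3| \lesssim U_\infty^{p-2} |h|^2$. By \eqref{equ:B1} and \eqref{equ:B2},
\[
 \bigl\| |v_t| |h| \bigr\|_{L^2_{t,x}} \lesssim \sum_{M > N} M^\eps N \Lambda \, \Lambda_M / M \lesssim N^\eps \Lambda^2.
\]
Together with \eqref{equ:high}, this handles $\mathcal R_3$.

\medskip

\noindent {\bf Step 4:} \emph{Conclusion.} Since $s > s_c$, Bernstein's inequality gives $E(v(0)) \lesssim_R N^{2-2s}$. As $G \geq 0$, the identity \eqref{equ:flux} shows that the energy of $v$ is $o(\Lambda^2)$ as $N \to \infty$. So is its flux averaged over any slab of null planes of width $1/N$. Since $v = P_{\leq 2N} v$, the averaged bound implies
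\[
 \|v_t + e \cdot \nabla v\|_{e,[0,T]} + \|e \times \nabla v\|_{e,[0,T]} = o(\Lambda).
\]
Writing $e \times \nabla v_t = e \times \nabla (v_t + e \cdot \nabla v) - (e \cdot \nabla)(e \times \nabla v)$, we get $\|v_t\|_{\cF} = o(N\Lambda)$. Also $\|v(t)\|_{L^2_x} \lesssim R + \|v_t\|_{L^\infty_t L^2_x}$. Thus the left side of \eqref{equ:B1} is $o(\Lambda)$.

Lemma~\ref{lem:linear} and \eqref{equ:F-full} now improve \eqref{equ:B2}. For $M < N$, the data at the left endpoint of $J$ are $o(\Lambda)$ by what we have just shown. For $M \geq N$ we take $J = [0,T]$ and use $\|u_M[0]\|_{\cH^1} \lesssim R M^{1-s}$.

Hence \eqref{equ:B1} and \eqref{equ:B2} hold on $[0,1]$ for some $N = N(R)$. The proposition follows from \eqref{equ:basic} and \eqref{equ:high}.
\end{proof}

\section{Proof of Theorem~\ref{thm:as}} \label{sec:as}

The energy argument of \cite{LM2} uses the lower bound $G \gtrsim |u|^{p+1}$, which is not available here. We use a high-low decomposition instead, as in \cite{LM1}.

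\begin{proof}[Proof of Theorem~\ref{thm:as}]
Let $\gamma = (p-1) / \min(1, 5-p)$. The hypothesis on $s$ says that $\gamma (1-s) < 1$. So we can fix $\alpha > 1 - s$ and $s' < s$ with $(\gamma - 1) \alpha < s'$. Fix $T > 0$ and an $\omega$ for which Lemma~\ref{lem:random} holds. Constants may depend on both. Put $z = (1 - P_{\leq N}) u_f^\omega$, $v = u - z$ and $\Lambda = N^\alpha$. Then $\Box v + F(v + z) = 0$ and $E(v(0)) \lesssim N^{2-2s}$.

The fixed point argument of \cite[Lemma 3.1]{LM2} uses only $F(0) = 0$ and $|DF(u)| \lesssim |u|^{p-1}$. It shows that if $\|v[t_0]\|_{\cH^1} \leq \Lambda$, then $v$ exists in $C_t \cH^1$ on an interval $I$ of length $\sim \Lambda^{-2(p-1)/(5-p)}$, with $\|v\|_{L^{q(p)}_I L^{2p}_x} \lesssim \Lambda$.

Suppose that $\|v[t]\|_{\cH^1} \leq \Lambda$ on $[0,T'] \subset [0,T]$. Then
\begin{equation} \label{equ:vbound}
 \|v\|^{p-1}_{L^{2(p-1)}_{t,x}([0,T'] \times \bR^3)} \lesssim \Lambda^\gamma.
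\end{equation}
For $p \leq 4$ this is Sobolev's inequality. For $p > 4$, interpolation between $L^\infty_t L^6_x$ and $L^{q(p)}_t L^{2p}_x$ bounds the same quantity on each $I$ by $C \Lambda^{p-1} |I|^{(5-p)/2} \lesssim 1$. Summing the squares over $O(|I|^{-1})$ intervals gives \eqref{equ:vbound}. Consequently,
\begin{align*}
 E(v(t)) &\lesssim N^{2-2s} + \Lambda \bigl\| (|v|^{p-1} + |z|^{p-1}) |z| \bigr\|_{L^1_t L^2_x} \\
 &\lesssim N^{2-2s} + \Lambda^{1 + \gamma} N^{-s'} + \Lambda = o(\Lambda^2).
\end{align*}
Since $G \geq 0$, it follows that $\|v[t]\|_{\cH^1} = o(\Lambda)$ on $[0,T']$. For large $N$, a continuity argument shows that the solution exists on $[0,T]$. It is a strong solution by \eqref{equ:vbound} and Lemma~\ref{lem:random}. It is unique by Lemma~\ref{lem:lwp}(1), whose proof does not involve $s$. As $T$ was arbitrary and negative times are handled in the same way, the proof is complete.
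\end{proof}

\end{document}
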